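# Minimum-cost directed networks for arbitrary connectivity requirements on few terminals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the design of a minimum-cost subgraph of a digraph in which prescribed sets of terminals are joined by vertex-disjoint paths. The requirements may be any family of pairs of terminal sets, so their number can be exponential in the number $q$ of terminals. We give a deterministic exact algorithm with running time $2^{(q\log n)^{O(1)}}$ for arbitrary digraphs on $n$ vertices and arbitrary non-negative costs. A single run returns a list of $2^{O(q^3)}$ subgraphs that contains an optimum for every family of requirements. In particular, directed survivable network design can be solved in quasi-polynomial time when the number of terminals and the connectivity are polylogarithmic. The same holds when the network must survive an arbitrary family of joint failures among polylogarithmically many arcs.

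## 1. Introduction

Finding a cheapest subgraph that connects given terminals is NP-hard in general. It becomes tractable, even in digraphs, when there are few terminals and each requirement asks for one path. Feldman and Ruhl [8] solved this case in time $n^{O(q)}$, and Feldmann and Marx [9] related its complexity to the cutwidth of optimal solutions. A network built from single paths, however, may not survive any failure.

In this paper, we ask whether few terminals still help when the requirements ask for several disjoint paths. There is reason for doubt, since finding two disjoint paths between two prescribed pairs of vertices is NP-complete in digraphs [11].

Earlier positive results restrict the graph, the solution or the notion of disjointness. Cheriyan, Laekhanukit, Naves and Vetta [6] gave a polynomial algorithm for rooted requirements of constant total size in *acyclic* digraphs. Chitnis et al. [7] treated two terminals with several paths in one direction and one in the other, in a model where parallel copies of arcs can be bought. For undirected graphs, Feldmann, Mukherjee and van Leeuwen [10] gave algorithms parameterized by solution size, or by treewidth and total demand, and Bansal et al. [4] treated connectivity two with constantly many terminals. We know of no published exact algorithm of subexponential running time for general digraphs with even a few terminals of connectivity two.

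We show that few terminals do help, whatever the requirements are. The running time is $2^{(q\log n)^{O(1)}}$, although there may be exponentially many requirements in $q$ (Theorem 5.1). Hence no version of the problem with polylogarithmically many terminals, in the sense of Section 2.2, is NP-hard unless NP has quasi-polynomial algorithms. Our bound remains quasi-polynomial for fixed $q$. We do not prove a polynomial bound in that case.

The idea behind the algorithm is as follows. We would like to cut an optimal network into pieces and optimize each piece separately. Separately optimized pieces may collide, so each must be confined to its own region of the digraph. The regions must in turn come from a small family that can be listed without knowing the optimum. We proceed in three steps:

1. We use optimality to find a short, balanced part of the unknown network that has few short disjoint connections to the rest (Section 3).
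2. We show that this part is captured by level sets of two distance functions, each specified by few vertices (Section 4).
3. We try all such level sets recursively, keeping one cheapest piece for each behaviour on its boundary (Section 5).

Steps 1 and 3 use the fact that all joint connectivity properties of a vertex set are read off from one matrix of pairwise path sums. This representation is classical [12, 15], and Kratsch and Wahlström [13] used it to compress cut problems.

Recursive cuts along distance functions also underlie recent algorithms for directed disjoint shortest paths [3, 14]; see also [5]. In that problem, the distance functions come with the input. Our paths need not be shortest, and suitable functions have to be derived from the optimality of the network as a whole.

Applications are given in Section 6. All proofs are in the appendix.

## 2. Preliminaries

### 2.1. Graph terminology

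Let $G=(V,E)$ be a digraph with $n\ge3$ vertices and no loops or parallel arcs. Paths are directed and may consist of one vertex. Disjoint means vertex-disjoint. We write $G[X]$ for the subgraph induced by $X$.

Each arc has an integer *length*, or cost, $\ell(e)\ge0$. The cost of a subgraph is the sum of its arc lengths. Replacing $\ell$ by $n^2\ell+1$ creates no new optimal solutions, so we assume throughout that $\ell\ge1$.

### 2.2. Linkage requirements

Let $A,B\subseteq V$ with $|A|=|B|$. An *$(A,B)$-linkage* consists of $|A|$ disjoint paths, each starting in $A$ and ending in $B$. The pairing of starts and ends is not prescribed. A subgraph *links* $(A,B)$ if it contains such a linkage. Its *linking system* on a vertex set $\Gamma$ is the family of all pairs of subsets of $\Gamma$ that it links.

**Definition 2.1.** (Feasible network) Let $T\subseteq V$ be a set of $q\ge1$ terminals, and let $\mathcal R$ be a family of pairs $(A,B)$ with $A,B\subseteq T$ and $|A|=|B|$. A subgraph containing $T$ is *feasible* if it links every pair in $\mathcal R$. It is *optimal* if it is feasible and has minimum cost.

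A vertex in $A\cap B$ must form a path by itself. Thus, for $F$ disjoint from $A\cup B$, linking $(A\cup F,B\cup F)$ means linking $(A,B)$ after all vertices of $F$ have been removed.

**Example 1.** Let $G$ have arcs $a\to z$, $z\to a'$, $b\to z$ and $z\to b'$ of length 1, and an arc $b\to b'$ of length 3. Require $(\{a,b\},\{a',b'\})$. The optimum consists of $a\to z\to a'$ and $b\to b'$. Optimizing the second path alone gives $b\to z\to b'$, which collides with the first. Confining the paths to the regions $\{a,z,a'\}$ and $\{b,b'\}$ removes the difficulty.

### 2.3. Linkages via path matrices

For a subgraph $F$, let $X_F$ be the $V\times V$ matrix with a separate variable at each arc of $F$ and zeros elsewhere. We call $\Theta_F=(I-X_F)^{-1}$ its *path matrix*.

**Lemma 2.1.** (Minors and linkages; cf. [12, 15]) *For $A,B\subseteq V(F)$ of equal size, $F$ links $(A,B)$ if and only if $\det\Theta_F[A,B]$ is not identically zero.*

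There can be exponentially many requirements, but they all concern the same $q\times q$ matrix. This has two consequences.

**Lemma 2.2.** (Few linkages suffice) *Choose any $(A,B)$-linkage for each $(A,B)\in\mathcal R$. Then some $q^2$ or fewer of these linkages, together with $T$, form a feasible subgraph.*

**Lemma 2.3.** (Few linking systems) *The number of possible linking systems on a set of $j$ vertices is $2^{O(j^3)}$.*

### 2.4. Residual distances

We use the standard residual network of a minimum-cost flow [2]. Let $c\ge0$ be arc lengths, and let $\varphi$ be a set of disjoint paths. The digraph $R(\varphi)$ has vertices $v^-,v^+$ for each $v\in V$, and the following arcs:

- $u^+\to v^-$, of length $c(u,v)$, for each arc $(u,v)$ of $G$;
- $v^-\to u^+$, of length $-c(u,v)$, for each arc $(u,v)$ of $\varphi$;
- $v^-\to v^+$, of length zero, for each $v$ outside $\varphi$;
- $v^+\to v^-$, of length zero, for each $v$ on $\varphi$.

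If $\varphi$ is a shortest linkage for its sets of starts and ends, then $R(\varphi)$ has no negative cycle. Given $N\subseteq V$, let $d$ be the distance in $R(\varphi)$ from $\{x^-:x\in N\}$, possibly infinite. For a vertex $v$ and an arc $e=(u,v)$ of $G$, define the possibly empty intervals

$$I(v)=(d(v^-),d(v^+)],\qquad I(e)=(d(u^+),d(v^-)].$$

**Lemma 2.4.** (Residual distances) *Let $\gamma(i)$ be the minimum total $c$-length of $i$ disjoint paths from $A$ to $B$, with $\gamma(i)=\infty$ if there are none. Let $\varphi$ attain $\gamma(i)<\infty$, and let $N\subseteq A$. Then:*

- *(a) $I(e)$ has length at most $c(e)$ for every arc $e$;*
- *(b) $d(v^-)\le d(v^+)$ for every $v$, with equality outside $\varphi$;*
- *(c) every real number belongs to $I(v)$ for at most $i$ vertices $v$;*
- *(d) $d(v^+)\ge\gamma(i+1)-\gamma(i)$ for every $v\in B$.*

We will often use the following observation. If a path runs from $u$ to $v$ and $d(u^-)<t\le d(v^+)$, then $t$ belongs to the interval of one of its vertices or arcs.

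## 3. Splitting the optimum when it is known

In this section and the next, we fix an optimal network $H$ with no isolated non-terminal vertices, and write $W=V(H)$. The constructions of this section are used only in the analysis.

Apply Lemma 2.2 to linkages inside $H$. Since lengths are positive, $H$ is a union of at most $p=2q^3$ paths, including one trivial path for each terminal. We call these paths *strands*. All in-degrees and out-degrees in $H$ are at most $p$.

For $X\subseteq W$, let $\partial X$ be the set of arcs of $H$ with exactly one end in $X$, and let $\partial^+X$ be those that leave $X$. A strand enters $X$ at most once more than it leaves $X$. Hence

$$|\partial X|\le(p+1)(|\partial^+X|+1).\tag{1}$$

Moreover, $\partial(X\cap X')\subseteq\partial X\cup\partial X'$ and $\partial(W\setminus X)=\partial X$.

To handle arbitrary costs, we measure sets by their *truncated length* at a scale $r>0$:

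$$\nu_r(X)=\sum_{e\in H[X]}\min\{\ell(e),r\}.$$

We use the following parameters, all bounded by a polynomial in $q$ and $\log n$:

$$s=\lceil6q^3\ln n\rceil,\qquad m=120s,\qquad\Lambda=18mq^3,$$

$$\beta=(p+1)(27q^3+pq+1),\qquad M=4sq,\qquad b_0=2(2\Lambda+s\beta+q).$$

### 3.1. Gates

**Definition 3.1.** (Gate) Let $C\subseteq D\subseteq W$ with $|\partial C|,|\partial D|\le\beta$. The pair $(C,D)$ is a *forward $r$-gate* if $G$ has no $2q$ disjoint paths, each of length at most $r$, from $C$ to $W\setminus D$. It is a *backward $r$-gate* if $G$ has no such $2q$ paths from $W\setminus D$ to $C$. We call $C$ its *inner set* and $D$ its *outer set*.

If $(C,D)$ is a forward gate, then its *opposite* $(W\setminus D,W\setminus C)$ is a backward gate. Note that a gate restricts paths in the whole digraph $G$, and not only in $H$.

The next lemma is where optimality enters. If all requirements could be routed cheaply around a long part of $H$, Lemma 2.2 would give a cheaper network. Some requirement must therefore be expensive to reroute, and its residual distances provide a gate.

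**Lemma 3.1.** (Existence of gates) *Let $Y,Z\subseteq W$, and suppose that $\nu_r(Z)\ge\Lambda r$. There is a forward $r$-gate $(C,D)$ such that*

$$|Y\cap(D\setminus C)|\le\frac{|Y|}{40s},\qquad\max\{\nu_r(Z\cap D),\,\nu_r(Z\setminus C)\}\le\Big(1-\frac1{3q^3}\Big)\nu_r(Z).$$

### 3.2. A short and balanced part

For a list of gates, the *core* $K$ is the intersection of the inner sets, and the *hull* $Z$ is the intersection of the outer sets. Both equal $W$ for the empty list. We shrink the hull while following the majority of a given set $Y$.

**Algorithm 3.1.** Shrinking at scale $r$

*Input:* $H$, a set $Y\subseteq W$ and a scale $r$.

*Output:* a list of $r$-gates.

1. Start with the empty list.
2. While $|K\cap Y|\ge\frac34|Y|$ and $\nu_r(Z)\ge\Lambda r$:
   - obtain a gate from Lemma 3.1;
   - append this gate or its opposite, choosing the one whose inner set contains more of $K\cap Y$.
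3. Return the list.

At large scales the core retains most of $Y$, while at the smallest scale it cannot. Combining two consecutive scales at which this behaviour changes gives the following result.

**Theorem 3.1.** (Balanced core and hull) *Let $Y\subseteq W$ with $|Y|>b_0$. There are a scale $r$ and a list of at most $2s$ $r$-gates whose core $K$ and hull $Z$ satisfy*

$$|K\cap Y|\ge\tfrac1{12}|Y|,\qquad|Z\cap Y|\le\tfrac45|Y|,\qquad\nu_r(Z)\le2\Lambda r.$$

## 4. Extracting candidate regions from the digraph

The core and hull depend on $H$. We now find a set between them that belongs to a family depending only on $G$, $\ell$ and $q$. Put

$$k=M+p(2s\beta+1+M+4\Lambda M),\qquad b_1=2(p+1)(2pM+4\Lambda M+2s\beta+1).$$

For every linked pair $(S,S')$ in $G$ with $|S|\le k$, fix a shortest $(S,S')$-linkage $\varphi(S,S')$ with respect to $\ell$.

**Definition 4.1.** (Splitter) Let $|N|\le k$, and let $d$ be the distance from $\{x^-:x\in N\}$ in $R(\varphi(S,S'))$. For real $t$, the set

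$$\{v\in V\setminus S':d(v^-)<t\}$$

is *elementary*. Sets obtained in the same way from the reverse of $G$ are also elementary. A *splitter* is an intersection of two elementary sets.

There are at most $2(n+1)^{3k+1}$ elementary sets. Each is obtained from one minimum-cost flow computation and one shortest-path computation.

**Lemma 4.1.** (Separation) *Let $K\subseteq Z\subseteq W$ and $O\subseteq W\setminus Z$. Suppose that $|\partial K|,|\partial Z|\le2s\beta$ and $\nu_r(Z)\le2\Lambda r$. Suppose also that $G$ has no $M$ disjoint paths, each of length at most $r$, from $K$ to $O$. Then there is an elementary set $U$ with*

$$K\subseteq U,\qquad U\cap O=\emptyset,\qquad|\partial(U\cap Z)|\le b_1/2.$$

*The same holds if the assumption on paths is made from $O$ to $K$ instead.*

We emphasize that $O$ can be arbitrarily large and long. Only $K$ needs to be covered by a few short paths.

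**Theorem 4.1.** (Balanced splitters) *For every $Y\subseteq W$ with $|Y|>b_0$, there is a splitter $Q$ such that*

$$|Y\cap Q|,\ |Y\setminus Q|\le\tfrac{11}{12}|Y|,\qquad|\partial(W\cap Q)|\le b_1.$$

## 5. Computing optimal networks

Once two pieces lie in disjoint regions, only their linking systems matter.

**Lemma 5.1.** (Gluing) *Let $F_1,F_2$ be disjoint subgraphs, let $\Gamma_i\subseteq V(F_i)$, and let $J$ be a set of arcs between $\Gamma_1$ and $\Gamma_2$. Suppose that $F_1',F_2'$ are disjoint and that $F_i'$ has the same linking system on $\Gamma_i$ as $F_i$. Then $F_1\cup F_2\cup J$ and $F_1'\cup F_2'\cup J$ have the same linking system on $\Gamma_1\cup\Gamma_2$.*

Put $h=\lceil12\ln n\rceil$ and $b=b_0+q+hb_1$.

**Algorithm 5.1.** $\mathrm{Solve}(U,\Gamma,j)$

*Input:* a region $U\subseteq V$, an interface $\Gamma\subseteq U$ with $|\Gamma|\le b$, and a depth $j\ge0$.

*Output:* a list of subgraphs of $G[U]$ containing $\Gamma$.

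1. Take as candidates all subgraphs of $G[U]$ that contain $\Gamma$ and have at most $b$ vertices.
2. If $j>0$, consider every splitter $Q$, and put $U_1=U\cap Q$ and $U_2=U\setminus Q$. For all $\Gamma_i\subseteq U_i$ with $|\Gamma_i|\le b$ and $\Gamma\subseteq\Gamma_1\cup\Gamma_2$:
   - compute $\mathcal L_i=\mathrm{Solve}(U_i,\Gamma_i,j-1)$ for $i=1,2$;
   - add the candidate $F_1\cup F_2\cup J$ for all $F_i\in\mathcal L_i$ and all sets $J$ of arcs of $G$ between $\Gamma_1$ and $\Gamma_2$.
3. For each linking system on $\Gamma$ that occurs, return one cheapest candidate.

The algorithm never refers to $\mathcal R$.

**Theorem 5.1.** (Optimal networks for all requirements) *The call $\mathrm{Solve}(V,T,h)$ takes time $2^{(q\log n)^{O(1)}}$ times a polynomial in the encoding length of the costs. It returns $2^{O(q^3)}$ subgraphs. For every family $\mathcal R$ for which $G$ is feasible, one of these subgraphs is optimal.*

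To solve a particular instance, we test each returned subgraph by maximum flow computations and take a cheapest feasible one.

## 6. Survivable and robust network design

In survivable network design, the requirements ask for given numbers of disjoint paths between ordered pairs of terminals. The paths are required to be arc-disjoint, or to be internally vertex-disjoint as well.

**Corollary 6.1.** (Survivable network design) *In directed or undirected graphs, both versions with $\tau$ terminals and maximum requirement $\kappa$ can be solved exactly in time $2^{(\tau\kappa\log n)^{O(1)}}$ times a polynomial in the input length.*

In the bulk-robust model [1], specified sets of arcs may fail together. We allow a separate requirement for each such set.

**Corollary 6.2.** (Joint failures) *Suppose in addition that $f$ arcs are vulnerable. For every set $F$ of vulnerable arcs and every ordered pair of terminals, let a number of paths, at most $\kappa$, be required to exist after $F$ fails. A cheapest subgraph meeting all these requirements can be found in time $2^{(\tau\kappa(f+1)\log n)^{O(1)}}$ times a polynomial in the input length.*

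## 7. Discussion

We showed that the cost of exact network design in digraphs is governed by the number of terminals, and not by the number or pattern of requirements. The path matrix reduces the requirements to $q^2$ linkages. Optimality then gives balanced cuts that can be described by few vertices.

The dependence on $q$ cannot be removed. Rooted design with connectivity two is W[1]-hard even when parameterized by solution size [10], so the exponent of $n$ must grow with $q$ unless FPT = W[1]. Since the problem is NP-hard for unrestricted $q$, replacing $q^{O(1)}$ by $q^{o(1)}$ in our exponent would give algorithms of time $2^{N^{o(1)}}$ for NP. It is also essential that the pairing within a linkage is free. With a prescribed pairing, feasibility is NP-complete for four terminals [11].

Our exponents are large, and the algorithm is not intended for practical use. Logarithmic factors enter through the number of gates and through the depth of the recursion. It would be interesting to remove both and obtain time $n^{q^{O(1)}}$ for arbitrary families of requirements.

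## Appendix: Proofs

### A.1. Proofs for Section 2

**Proof of Lemma 2.1.** Jacobi's identity gives

$$\det\Theta_F[A,B]=\pm\frac{\det\big((I-X_F)[V\setminus B,\,V\setminus A]\big)}{\det(I-X_F)}.$$

Nonzero terms of the numerator correspond to bijections $\sigma:V\setminus B\to V\setminus A$ such that, for each $v$, either $\sigma(v)=v$ or $(v,\sigma(v))$ is an arc of $F$. Different bijections give different monomials, so no terms cancel. Following $\sigma$ from each vertex of $A$ until $B$ is reached gives a linkage. Conversely, a linkage gives such a bijection by fixing all vertices outside it. ∎

**Proof of Lemma 2.2.** Let $\mathcal V(F)\subseteq\mathbb C^{T\times T}$ be the Zariski closure of the set of values of $\Theta_F[T,T]$. It is the closure of the image of an affine space under a rational map, and is therefore irreducible. Setting variables to zero shows that $F\subseteq F'$ implies $\mathcal V(F)\subseteq\mathcal V(F')$.

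Start with the arcless graph on $T$. While some $(A,B)\in\mathcal R$ is not linked, add its chosen linkage. By Lemma 2.1, the corresponding minor vanishes on the old variety but not on the new one. Both are irreducible, so the dimension strictly increases. This can happen at most $q^2$ times. ∎

**Proof of Lemma 2.3.** Let $|\Gamma|=j$. Substitute complex values for the variables so that $I-X_F$ is invertible and every nonzero minor of $\Theta_F[\Gamma,\Gamma]$ stays nonzero. By Lemma 2.1, the linking system is then the zero pattern of the minors of a complex $j\times j$ matrix.

Rónyai, Babai and Ganapathy [16] showed that $a$ polynomials of degree at most $\delta$ in $N$ variables have at most $\binom{a\delta+N}{N}$ zero patterns. Taking $a\le4^j$, $\delta=j$ and $N=j^2$ gives at most $(j4^j+1)^{j^2}$ patterns. ∎

**Proof of Lemma 2.4.** Regard $\varphi$ as an integral flow in the network with arcs $v^-\to v^+$ of capacity one and arcs $u^+\to v^-$ of unlimited capacity. Then $R(\varphi)$ is its residual network. A negative cycle would give a cheaper flow with the same starts and ends. Deleting the cycles of that flow would give a shorter linkage, so there is no negative cycle.

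Part (a) follows from the arc $u^+\to v^-$.

If $v$ is outside $\varphi$, the only arc into $v^+$ comes from $v^-$ and has length zero. If $v$ is on $\varphi$, there is an arc $v^+\to v^-$ of length zero. This proves (b).

For an arc $(u,v)$ of $\varphi$, the reverse arc gives $d(u^+)\le d(v^-)$. Thus the vertex intervals along one path of $\varphi$ are disjoint. All other vertex intervals are empty, which proves (c).

Finally, let $v\in B$ with $d(v^+)<\infty$. Augment along a shortest path from $\{x^-:x\in N\}$ to $v^+$. The resulting integral flow has cost $\gamma(i)+d(v^+)$ and contains $i+1$ disjoint paths from $A$ to $B$. Lengths in $G$ are non-negative, so (d) follows. ∎

### A.2. Proofs for Section 3

**Proof of Lemma 3.1.** Put $L=\nu_r(Z)$ and $g=L/q^3$. Define auxiliary lengths

$$c(e)=\begin{cases}\min\{\ell(e),r\}&\text{if }e\in H[Z],\\0&\text{if }e\text{ is another arc of }H,\\\ell(e)&\text{if }e\notin H.\end{cases}$$

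Then $c\le\ell$ and $c(H)=L$.

*Step 1: some requirement is expensive.* Let $H'$ be feasible. By optimality of $H$, we have

$$c(H'\setminus H)=\ell(H'\setminus H)\ge\ell(H\setminus H')\ge c(H\setminus H'),$$

where the differences refer to arc sets. Hence $c(H')\ge L$.

Apply Lemma 2.2 to linkages of minimum $c$-length. It follows that some $(A,B)\in\mathcal R$ has no linkage of $c$-length less than $L/q^2$. In the notation of Lemma 2.4, there is therefore an $i<|A|\le q$ with $\gamma(i+1)-\gamma(i)\ge g$.

Apply that lemma with $N=A$. Then $d(v^-)\le0$ on $A$ and $d(v^+)\ge g$ on $B$.

*Step 2: the levels are covered by arcs of $H[Z]$.* Let $\chi(t)$ be the number of arcs $e$ of $H$ with $t\in I(e)$. By Lemma 2.4(a),

$$\int\chi(t)\,dt\le L=q^3g.\tag{2}$$

Fix $t\in(0,g]$. The network $H$ contains an $(A,B)$-linkage, which has more than $i$ paths. Each of these contains a vertex or arc whose interval contains $t$. By Lemma 2.4(c), at least one contains such an arc $e$. This arc has $c(e)>0$, and so belongs to $H[Z]$. Thus

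$$(0,g]\subseteq\bigcup_{e\in H[Z]}I(e).\tag{3}$$

*Step 3: choosing two levels.* Divide $[g/3,2g/3)$ into $m$ half-open windows of width $w=g/(3m)$. Since $L\ge\Lambda r$, we have $w\ge6r$.

By (2), fewer than $m/3$ windows have $\int\chi>9q^3w$. Also, at most $m/3$ windows contain $d(v^+)$ for more than $3|Y|/m$ vertices $v\in Y$. Choose a window with neither property.

Choose $t_1$ in its first third and $t_2$ in its last third with $\chi(t_1),\chi(t_2)\le27q^3$. Then $t_2-t_1\ge2r$. Put

$$C=\{v\in W:d(v^+)<t_1\},\qquad D=\{v\in W:d(v^+)<t_2\}.$$

By the choice of window, $|Y\cap(D\setminus C)|\le3|Y|/m=|Y|/(40s)$.

*Step 4: the pair is a gate.* If an arc $e=(u,v)$ of $H$ leaves $C$, then $t_1\in I(e)$ or $t_1\in I(v)$. There are at most $27q^3$ arcs of the first kind and at most $pq$ of the second. By (1), $|\partial C|\le\beta$. The same argument applies to $D$.

Consider a path of length at most $r$ in $G$ from $C$ to $W\setminus D$. The intervals of its vertices and arcs cover $[t_1,t_2]$, and its arc intervals have total length at most $r$. Its vertex intervals therefore cover at least half of $[t_1,t_2]$. By Lemma 2.4(c), there are at most $2i<2q$ disjoint such paths.

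*Step 5: both sides lose length.* Consider the arcs of $H[Z]$ whose intervals meet $[2g/3,g]$. By (3), their total $c$-length is at least $g/3$. Their heads lie outside $D$, so $\nu_r(Z\cap D)\le L-g/3$.

Likewise, the arcs of $H[Z]$ whose intervals meet $(0,g/3]$ have total $c$-length at least $g/3$. Their tails lie in $C$, so $\nu_r(Z\setminus C)\le L-g/3$. ∎

**Proof of Theorem 3.1.** Fix one run of Algorithm 3.1 for each $r\in\{1,2,4,\dots\}$. Initially $\nu_r(Z)\le n^2r$, and each iteration multiplies this quantity by at most $1-1/(3q^3)$. Hence a run has at most $s$ iterations.

Call a run *successful* if it ends with $|K\cap Y|\ge\frac34|Y|$. In that case, $\nu_r(Z)<\Lambda r$.

In an unsuccessful run, consider the last iteration. The two available inner sets together cover $W$ except for $D\setminus C$. The final core therefore satisfies

$$|K\cap Y|\ge\tfrac12\big(\tfrac34-\tfrac1{40}\big)|Y|\ge\tfrac13|Y|.$$

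Moreover, $Z\setminus K$ lies in the union of the differences between outer and inner sets. Thus

$$|Z\cap Y|\le\big(\tfrac34+\tfrac1{40}\big)|Y|\le\tfrac45|Y|.$$

Every run with $r\ge\ell(H)$ is successful, because its loop is never entered.

Suppose that the run with $r=1$ were successful. Since $\ell\ge1$, the graph $H[Z]$ would have fewer than $\Lambda$ arcs. Every vertex of $Z$ is a terminal, an end of one of these arcs, or an end of an arc in $\partial Z$. Hence $|Z|\le2\Lambda+q+s\beta=b_0/2$. This contradicts $|K\cap Y|\ge\frac34|Y|$.

There is therefore an $r$ whose run is unsuccessful while the run at $2r$ is successful. Every $2r$-gate is an $r$-gate, so we may concatenate the two lists. The combined core contains at least $(\frac13-\frac14)|Y|$ vertices of $Y$. The combined hull $Z$ contains at most $\frac45|Y|$ of them. Since $Z$ lies in the hull of the successful run, $\nu_r(Z)\le\nu_{2r}(Z)\le2\Lambda r$. ∎

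### A.3. Proofs for Section 4

**Proof of Lemma 4.1.** Put $\rho=r/(2M)$. Let $\gamma(i)$ be the minimum total $\ell$-length of $i$ disjoint paths from $K$ to $O$. We have $\gamma(0)=0$ and $\gamma(M)>r$. Hence there is an $i<M$ with $\gamma(i)<\infty$ and

$$\gamma(i+1)-\gamma(i)>2\rho.$$

Let $S$ and $S'$ be the starts and ends of a system attaining $\gamma(i)$. Then $\varphi=\varphi(S,S')$ also attains $\gamma(i)$. Since lengths are positive, $\varphi$ meets $K$ only in $S$ and meets $O$ only in $S'$. Otherwise one of its paths could be shortened.

*Choosing the sources.* Each strand meets $K\setminus S$ in at most $2s\beta+1+M$ maximal subpaths. Divide these greedily into pieces of length at most $\rho$, omitting the arc between consecutive pieces.

A piece together with the omitted arc that follows it has length greater than $\rho$. Its truncated length is therefore at least $\rho$. These arc sets are disjoint along a strand and lie in $H[Z]$. Hence each strand has at most $\nu_r(Z)/\rho\le4\Lambda M$ omitted arcs.

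Let $N$ consist of $S$ and the first vertices of all pieces. Then $N\subseteq K$ and $|N|\le k$. Let $d$ be the corresponding distance in $R(\varphi)$.

*Separating the sets.* The pieces avoid $\varphi$, so they can be traversed in $R(\varphi)$ at their own length. Thus $d(v^-)\le\rho$ for all $v\in K$. For $v\in O\setminus S'$, Lemma 2.4(b) and (d) give $d(v^-)=d(v^+)>2\rho$.

It follows that, for every $t\in(\rho,2\rho]$, the elementary set

$$U_t=\{v\in V\setminus S':d(v^-)<t\}$$

contains $K$ and avoids $O$.

*Bounding the boundary.* Suppose that an arc $e=(u,v)$ of $H[Z]$ leaves $U_t$. Then $v\in S'$, or $t\in I(u)$, or $t\in I(e)$. The first two cases account for at most $2pM$ arcs, by the degree bound and Lemma 2.4(c).

Choose $t$ uniformly from $(\rho,2\rho]$. The third case has probability at most $\min\{\ell(e),\rho\}/\rho$. The expected number of arcs in this case is thus at most $\nu_r(Z)/\rho\le4\Lambda M$.

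Including the arcs that leave $Z$, we find a $t$ with

$$|\partial^+(U_t\cap Z)|\le2pM+4\Lambda M+2s\beta.$$

Now (1) gives the stated bound. For the last assertion of the lemma, reverse all arcs and all strands. ∎

**Proof of Theorem 4.1.** Take the gates of Theorem 3.1. Their core and hull satisfy $|\partial K|,|\partial Z|\le2s\beta$.

Let $O_1$ be the union of the sets $W\setminus D$ over the forward gates $(C,D)$. Let $O_2$ be the corresponding union over the backward gates. Then $O_1\cup O_2=W\setminus Z$.

There are at most $2s$ gates, and $K$ lies in every inner set. Hence $G$ has fewer than $2s\cdot2q=M$ disjoint paths of length at most $r$ from $K$ to $O_1$. The same holds for paths from $O_2$ to $K$.

Lemma 4.1 gives elementary sets $U_1,U_2$ that contain $K$ and avoid $O_1,O_2$, respectively. For $Q=U_1\cap U_2$, we have

$$K\subseteq W\cap Q=(U_1\cap Z)\cap(U_2\cap Z)\subseteq Z.$$

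The balance follows from Theorem 3.1, and $|\partial(W\cap Q)|\le b_1/2+b_1/2$. ∎

### A.4. Proofs for Sections 5 and 6

**Proof of Lemma 5.1.** Take an $(A,B)$-linkage in $F_1\cup F_2\cup J$ with $A,B\subseteq\Gamma_1\cup\Gamma_2$. Deleting its arcs in $J$ leaves an $(A_i,B_i)$-linkage in each $F_i$, where $A_i,B_i\subseteq\Gamma_i$. Replace this by an $(A_i,B_i)$-linkage in $F_i'$, and restore the deleted arcs.

In the resulting subgraph, all in-degrees and out-degrees are at most one. The vertices of in-degree zero are exactly those in $A$, and the vertices of out-degree zero are exactly those in $B$. Discarding cycles leaves an $(A,B)$-linkage. The converse is symmetric. ∎

**Proof of Theorem 5.1.** *Running time.* The parameters $k,b,h$ are polynomial in $q$ and $\log n$. Each call makes $n^{O(k+b)}$ recursive calls, and the depth is $h$. By Lemma 2.3, every returned list has size $2^{O(b^3)}$, and the final list has size $2^{O(q^3)}$.

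Line 1 generates at most $(n+1)^b2^{b^2}$ candidates. In line 2, there are at most $2^{2b^2}$ choices for $J$. The linking system of a candidate is computed by at most $4^b$ maximum flow computations. Together, these bounds give the claimed time.

*Correctness.* Fix a family $\mathcal R$ for which $G$ is feasible, and an optimum $H$ as in Section 3. Build a binary tree of regions with root $V$. If a region $U$ has $|U\cap W|>b_0$, apply Theorem 4.1 to $Y=U\cap W$, and give $U$ the children $U\cap Q$ and $U\setminus Q$. Since $(11/12)^hn\le1$, the tree has depth at most $h$.

Each split adds at most $b_1$ boundary arcs, so $|\partial(U\cap W)|\le hb_1$ at every node. Let $\Gamma_U$ consist of the terminals in $U$ and the ends in $U$ of these arcs. Then $|\Gamma_U|\le b$ and $\Gamma_V=T$.

We claim the following for every node $U$ whose subtree has height at most $j$. The list $\mathrm{Solve}(U,\Gamma_U,j)$ contains a subgraph that costs no more than $H[U\cap W]$ and has the same linking system on $\Gamma_U$.

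At a leaf, $H[U\cap W]$ is itself a candidate in line 1, and the claim follows from line 3.

Otherwise, let $U_1,U_2$ be the children of $U$, and let $J$ be the set of arcs of $H$ between them. The ends of these arcs lie in $\Gamma_{U_1}\cup\Gamma_{U_2}$, and this union contains $\Gamma_U$. By induction, the two recursive calls return suitable subgraphs $F_1,F_2$. They are disjoint because their regions are disjoint.

Line 2 forms $F_1\cup F_2\cup J$, whose cost is at most that of $H[U\cap W]$. By Lemma 5.1, it has the required linking system. Line 3 retains it or an equivalent candidate of no greater cost, which proves the claim.

At the root, we obtain a subgraph with the same linking system on $T$ as $H$ and no greater cost. This subgraph is optimal. ∎

**Proof of Corollaries 6.1 and 6.2.** Replace each arc $e=(u,v)$ by an arc $e^-\to e^+$ of the same cost. Add arcs of cost zero from every copy of $u$ to $e^-$, and from $e^+$ to every copy of $v$. For an undirected edge, add these arcs for both orientations, using the same pair $e^-,e^+$. The copies are defined as follows.

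- For arc-disjoint paths, every vertex has $\kappa$ copies.
- For internally vertex-disjoint paths, every vertex has one copy. Each terminal also has $\kappa$ source copies, whose incoming arcs are deleted, and $\kappa$ sink copies, whose outgoing arcs are deleted.

A requirement of $j$ paths from $u$ to $v$ becomes a pair $(A,B)$. Here $A$ consists of $j$ copies of $u$ and $B$ of $j$ copies of $v$, with source and sink copies used in the second version.

Disjoint paths in the original graph lift to an $(A,B)$-linkage. In the first version, the $i$th path uses the $i$th copies throughout. Conversely, a linkage projects to walks with the required disjointness, and these can be shortened to paths.

To impose the requirement after a set $F$ of vulnerable arcs has failed, add $\{e^-:e\in F\}$ to both $A$ and $B$. The new instance has polynomially many vertices in the input length and $\kappa$, and at most $2\tau\kappa+f$ terminals. Theorem 5.1 applies. ∎
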